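\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hZ}{\widehat{\mathbb{Z}}}
\newcommand{\hF}{\widehat{F}}
\newcommand{\hM}{\widehat{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ol}{\overline}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Stab}{\operatorname{Stab}}

\title{Words in Free Groups are Determined by their Measures on Finite Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two elements of a finitely generated free group $F$ that lie in the same orbit of $\Aut(\hF)$ lie in the same orbit of $\Aut(F)$. Equivalently, a word is determined up to automorphism by the measures it induces on finite groups. This answers a question of Amit--Vishne, Shalev and Puder--Parzanchevski. We first prove a theorem that locates the finite linear relations in the completion of a finitely presented $\mathbb{F}_2F$-module. We apply it to a module attached to the word, and find that the word singles out an abstract subgroup of $\hF$ containing $F$. This subgroup is the fundamental group of the relative JSJ decomposition of $F$, with its cyclic and surface vertex groups completed. Its action on a tree then allows us to recover $F$ and the word.
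\end{abstract}

\section{Introduction}

This paper determines how much of an element of a free group can be seen in finite groups. A word $w$ in a free group $F$ of finite rank induces a probability measure on every finite group $Q$, namely the distribution of $f(w)$ for a uniformly random homomorphism $f\colon F\to Q$. Words in the same $\Aut(F)$-orbit induce the same measures. The converse is a well-known conjecture \cite{AV,Sh,PP}. By \cite{HMP} it says that every word $w$ is \emph{profinitely rigid}: the orbit of $w$ under the automorphisms of the profinite completion $\hF$ meets $F$ only in $\Aut(F)w$.

Puder and Parzanchevski \cite{PP} proved this for primitive words (see \cite{W18,GJ} for other proofs). Hanany, Meiri and Puder \cite{HMP} proved it for $[x,y]$ and for powers of profinitely rigid words, Wilton \cite{W21} for surface words, and Ascari and Fruchter \cite{AF} for partial surface words. Jaikin-Zapirain, Souza and Zalesskii \cite{JSZ} detected free splittings in profinite completions, and deduced that profinite rigidity of a word is unaffected by adding free generators. The version of the problem for subgroups is studied in \cite{Si}, and there are related recent theorems on surface and Kleinian groups \cite{WX,X}. To our knowledge the conjecture was known only for special families of words.

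We prove it in general, and for several conjugacy classes at once.

\begin{theorem}\label{main}
Let $F,F'$ be free groups of finite rank, let $w_1,\dots,w_r\in F$ and let $w'_1,\dots,w'_r\in F'$. Suppose that an isomorphism $\Phi\colon\hF\to\hF'$ takes each $w_i$ to a conjugate of $w'_i$. Then some isomorphism $F\to F'$ takes each $w_i$ to a conjugate of $w'_i$.
\end{theorem}

\begin{corollary}\label{measures}
Two elements of $F$ induce the same measure on every finite group if and only if they lie in the same $\Aut(F)$-orbit. The same holds for $r$-tuples of elements and their joint distributions. Every $\Aut(F)$-orbit in $F^r$ is closed in the profinite topology.
\end{corollary}

Often $\Phi$ itself is discrete, even for virtually free groups, which in general are not determined by their completions \cite{GZ}. Let $w$ be an element of infinite order in a finitely generated virtually free group $G$. Call $w$ \emph{rigid} if, for some free normal subgroup $F$ of finite index, the maximal cyclic subgroups of $F$ that contain a non-trivial power of a $G$-conjugate of $w$ form a rigid pattern (Definition \ref{pairs}). If $G$ is free and non-abelian, this holds whenever $G$ has no free or cyclic splitting relative to $w$, which is the generic situation \cite{CMan}.

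\begin{corollary}\label{vfree}
Let $G,G'$ be finitely generated virtually free groups and let $w\in G$ be rigid. If an isomorphism $\Phi\colon\widehat G\to\widehat G'$ takes $w$ to a conjugate of an element of $G'$, then $\Phi(G)$ is conjugate to $G'$.
\end{corollary}

Our plan resembles the one used by MacQuarrie and Zalesskii \cite{MZ} for virtually free pro-$p$ groups: a detection theorem for profinite modules, an embedding of the group into a larger free construction, and a final step in combinatorial group theory. The ingredients are different, and the module theorem is the following. Let $k=\mathbb{F}_2$. For a finitely presented left $kF$-module $M$, put $\hM=\varprojlim M_N$, where $N$ runs over the normal subgroups of finite index in $F$ and $M_N$ is the module of coinvariants.

\begin{theorem}\label{relations}
Let $M$ be a finitely presented $kF$-module. Let $\Gamma(M)$ be the abstract subgroup of $\hF$ generated by $F$ and by the closures of the stabilizers in $F$ of the non-zero elements of $M$. Suppose that
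\begin{equation}\label{rel}
g_1m_1+\dots+g_nm_n=0\quad\text{in }\hM,\qquad g_i\in\hF,\ m_i\in M,
\end{equation}
and that no non-empty proper subsum vanishes. Then $g_1,\dots,g_n$ lie in one left coset of $\Gamma(M)$.
\end{theorem}

We apply this to a module whose relations are the edge cut sets of the line pattern of $w_1,\dots,w_r$, in the sense of Cashen and Macura \cite{CM}. The completion of this module is preserved by $\Phi$, and it follows that $\Gamma(M)$ is preserved up to conjugacy. One cannot hope to recover $F$ itself in this way, because there are Dehn twists with exponents in $\hZ$ and Galois automorphisms of profinite surface groups. Using Cashen's relative JSJ theory \cite{C}, we show in Section \ref{embedding} that $\Gamma(M)$ differs from $F$ only in these two respects.

The full profinite completion is needed. The word $x^2yx^{-1}y^{-1}$ is primitive in every pro-$p$ completion of the free group on $x,y$, but it is not primitive.

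Our notation for profinite groups follows \cite{RZ}, and a bar denotes closure. Generation, trees and graphs of groups are always meant in the abstract sense of \cite{Se}. We freely use the consequence of M.~Hall's theorem that a finitely generated subgroup $H\leqslant F$ is closed in the profinite topology and satisfies $\ol H=\widehat H$.

\section{Modules}

We first prove Theorem \ref{relations}, and then introduce the modules to which it will be applied. Fix a basis $X$ of $F$. The letter $N$ always denotes a normal subgroup of finite index in $F$. The first lemma is the usual linearization of a presentation; for its last assertion compare \cite{RR}.

\begin{lemma}\label{linear}
Let $M$ be a finitely presented $kF$-module. Every finite subset of $M$ lies in a finite subspace $V$ such that, with $V_x=V\cap xV$, the module $M$ is the quotient of $kF\otimes_kV$ by the relations
\begin{equation}\label{lin}
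g\otimes v=gx\otimes x^{-1}v\qquad(g\in F,\ x\in X,\ v\in V_x).
\end{equation}
Moreover $V$ embeds in some $M_N$, so that $M$ embeds in $\hM$.
\end{lemma}

\begin{proof}
Take a finite presentation whose generators $m_j$ include the given subset. Let $B$ be a ball about $1$ in $F$ that supports all coefficients of the relators, and let $V$ be spanned by the $bm_j$ with $b\in B$. The module $M'$ defined by \eqref{lin} maps onto $M$. Induction on the length of $b\in B$ gives $b\otimes m_j=1\otimes bm_j$ in $M'$. Hence the $1\otimes m_j$ generate $M'$ and satisfy the relators, and $M'=M$.

Extend each injection $x^{-1}\colon V_x\to V$ to a linear automorphism of $V$. This makes $V$ a finite $kF$-module. By \eqref{lin} the identity of $V$ extends to a homomorphism $M\to V$, which factors through some $M_N$.
\end{proof}

Consider any relation \eqref{rel} with $n\geqslant2$, and choose $V$ as in Lemma \ref{linear} containing all the $m_i$. For a non-empty proper subset $I$ of $\{1,\dots,n\}$ put $s_I=\sum_{i\in I}g_im_i$. Let $T_N$ be the Cayley graph of $F/N$, with an edge $(\gamma,x)$ from $\gamma$ to $\gamma x$. Define a subgraph $S_N(I)$ of $T_N$ as follows. It contains the vertex $\gamma$ if $s_I\in\gamma V$ holds in $M_N$, and it contains the edge $(\gamma,x)$ if $s_I\in\gamma V_x$ holds in $M_N$. We write $gN$ for the image of $g\in\hF$ in $F/N$. Note that $g_iN$ is a vertex of $S_N(\{i\})$.

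The next proof counts crossings of an edge modulo $2$, a device familiar from constructive proofs of the Ribes--Zalesskii product theorem \cite{AS}.

\begin{lemma}\label{connected}
The vertices $g_1N,\dots,g_nN$ lie in one connected component of $\bigcup_IS_N(I)$.
\end{lemma}

\begin{proof}
Let $e=(\gamma,x)$ be an edge of $T_N$. For $g\in F$, let $\varepsilon_e(g)\in k$ count the crossings of $e$ by the path that starts at $1$ and has label $g$. Then $\varepsilon_e(hg)=\varepsilon_e(h)+\varepsilon_e(g)$ for $h\in N$. So $\varepsilon_e$ factors through $F/N_1$, where $N_1=N^2[N,N]$, and it extends continuously to $\hF$.

Let $\lambda$ be a linear form on $M_N$ that vanishes on $\gamma V_x$. Define a linear form on $kF\otimes V$ by
$$\mu(g\otimes v)=\varepsilon_e(g)\lambda(gv).$$
For $y\in X$ and $v\in V_y$, its values on $g\otimes v$ and $gy\otimes y^{-1}v$ differ by $(\varepsilon_e(g)+\varepsilon_e(gy))\lambda(gv)$. The first factor is zero unless $(gN,y)=e$, and in that case the second is zero. Hence $\mu$ is a form on $M$. It is $N_1$-invariant, so it extends continuously to $\hM$, and $\mu(gv)=\varepsilon_e(g)\lambda(gv)$ for all $g\in\hF$ and $v\in V$.

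Applying $\mu$ to \eqref{rel} gives $\lambda(s_I)=0$, where $I=\{i\mid\varepsilon_e(g_i)=1\}$. As $\lambda$ was arbitrary, $e$ belongs to $S_N(I)$ whenever this set $I$ is non-empty and proper. In particular, every edge with $\varepsilon_e(g_1)\neq\varepsilon_e(g_i)$ lies in $\bigcup_IS_N(I)$. For fixed $i$, these edges form a $1$-chain modulo $2$ with boundary $g_1N+g_iN$, so they join $g_1N$ to $g_iN$.
\end{proof}

\begin{lemma}\label{two}
If $gm=m'$ with $m,m'\in M$ and $g\in\hF$, then $g\in F\,\ol{\Stab_F(m)}$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{connected} to the relation $m'+gm=0$, with $N$ so small that $V$ embeds in $M_N$. Both partial sums equal $m'$, so there is a path from $1$ to $gN$ in $S_N(\{1\})$. Let $u\in F$ be its label.

At each vertex $\gamma$ of the path there is a unique $v_\gamma\in V$ with $\gamma v_\gamma=m'$ in $M_N$. If $(\gamma,x)$ is an edge of the path, then $v_\gamma\in V_x$, and uniqueness gives $v_{\gamma x}=x^{-1}v_\gamma$ in $M$. Since $v_1=m'$ and $v_{gN}=m$, we obtain $um=m'$. As $uN=gN$ and $N$ is arbitrarily small, $g$ lies in the closure of $\{u\in F\mid um=m'\}$. This set is a left coset of $\Stab_F(m)$.
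\end{proof}

\begin{proof}[Proof of Theorem \ref{relations}]
Write $\Gamma=\Gamma(M)$ and assume $n\geqslant2$. Because $V$ is finite, the set $S(I)=\{g\in\hF\mid s_I\in gV\}$ is the inverse limit of the vertex sets of the $S_N(I)$. If $g,h\in S(I)$, then $gv=hv'=s_I\neq0$ for some $v,v'\in V$, so $h^{-1}g\in\Gamma$ by Lemma \ref{two}. Thus each $S(I)$ is contained in one coset of $\Gamma$.

Colour $I$ red if $S(I)$ meets $g_1\Gamma$, and blue otherwise. If $I$ is red and $J$ is blue, then $S(I)\cap S(J)=\emptyset$. By compactness there is an $N$ such that $S_N(I)$ and $S_N(J)$ are disjoint for all such pairs. The set $\{1\}$ is red, so Lemma \ref{connected} forces every $\{i\}$ to be red. Since $g_i\in S(\{i\})$, we get $g_i\in g_1\Gamma$.
\end{proof}

Denote by $M^+$ the linear span of $\Gamma(M)M$ in $\hM$.

\begin{corollary}\label{direct}
The sum of the subspaces $gM^+$, one for each coset $g\Gamma(M)$ in $\hF$, is direct.
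\end{corollary}

\begin{proof}
Expand a linear dependence between these subspaces in the form \eqref{rel}, and partition it into minimal vanishing subsums. Each of these involves only one coset.
\end{proof}

A \emph{pattern} in $F$ is a set $\cL$ of maximal cyclic subgroups, called \emph{lines}, that is a union of finitely many conjugacy classes. A line has an axis in the Cayley tree $T$ of $F$, and two ends in the boundary $\partial F$. Distinct lines have no common end. The \emph{decomposition space} of $(F,\cL)$ is obtained from $\partial F$ by identifying the two ends of each line. The \emph{Whitehead graph} at a vertex $g$ of $T$ has as vertices the edges of $T$ at $g$. It has one edge for each axis through $g$, joining the two edges at $g$ that this axis uses.

\begin{definition}\label{pairs}
Let $F$ be non-abelian. The pair $(F,\cL)$, or the pattern $\cL$, is
\begin{itemize}
\item \emph{indecomposable} if $F$ has no non-trivial free product decomposition in which each line is conjugate into a factor;
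\item a \emph{surface pair} if $F$ is the fundamental group of a compact surface and $\cL$ is the set of all its boundary subgroups;
\item \emph{rigid} if it is not a surface pair, and $F$ fixes a vertex in every action on a tree with trivial or cyclic edge stabilizers in which each line fixes a vertex.
\end{itemize}
\end{definition}

We quote two results. The first is Whitehead's cut vertex lemma \cite{Wh,St,CM}. The second is Cashen's characterization of rigidity \cite{C}, which builds on work of Otal \cite{O}.

\begin{theorem}\label{quoted}
\begin{enumerate}
\item[(i)] If $(F,\cL)$ is indecomposable, then for some basis of $F$ the Whitehead graph is connected and has no cut vertex.
\item[(ii)] If $(F,\cL)$ is rigid, then the complement of any set of at most two points in the decomposition space is connected.
\end{enumerate}
\end{theorem}

We identify sets with their $k$-valued characteristic functions. For a clopen subset $U$ of $\partial F$, let $\delta U$ be the set of lines with exactly one end in $U$. If $U$ is the set of ends on one side of an edge $e$ of $T$, then $\delta U$ is the finite set $\delta e$ of lines whose axes contain $e$. Every clopen set is a finite sum of such sides. So the sets $\delta U$ form a finitely generated submodule of the permutation module $k[\cL]$, spanned by the $\delta e$. Hence
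$$M(F,\cL)=k[\cL]\big/\{\delta U\mid U\text{ clopen}\}$$
is a finitely presented $kF$-module. We write $[\ell]$ for the class of a line $\ell$, and also $[u]$ if $\ell=\langle u\rangle$.

Let $\langle u_1\rangle,\dots,\langle u_r\rangle$ represent the distinct conjugacy classes in $\cL$, and let $\langle u'_1\rangle,\dots,\langle u'_r\rangle$ do the same for a pattern $\cL'$ in $F'$. A \emph{matching} of the two pairs is an isomorphism $\Phi\colon\hF\to\hF'$ together with elements $h_i\in\hF'$ such that
$$\Phi(u_i)=h_iu'_ih_i^{-1}\qquad(i=1,\dots,r).$$

\begin{lemma}\label{invariance}
Put $M=M(F,\cL)$ and $M'=M(F',\cL')$. A matching induces a continuous linear isomorphism $\Phi_*\colon\hM\to\hM'$ with $\Phi_*[u_i]=h_i[u'_i]$ and $\Phi_*(gm)=\Phi(g)\Phi_*(m)$ for $g\in\hF$, $m\in\hM$.
\end{lemma}

\begin{proof}
The module $M_N$ is the quotient of $k[N\backslash\cL]$ by the images of the $\delta e$. Let $z_\ell$ generate $N\cap\ell$. The coefficient of $N\ell$ in the image of $\delta e$ is the number of times that $z_\ell$, as a loop in $T_N$, crosses the image of $e$. These crossing numbers span $\Hom(N,k)$ as $e$ varies. Therefore the relations of $M_N$ are
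$$\sum_{N\ell\in N\backslash\cL}\chi(z_\ell)\,N\ell=0\qquad(\chi\in\Hom(\ol N,k)).$$
Here $\chi(z_\ell)=1$ precisely when the continuous character $\chi$ is non-trivial on $\ol N\cap\ol\ell$. Also $N\backslash\cL=\bigsqcup_i\ol N\backslash\hF/\ol{\langle u_i\rangle}$. So, if $\ol{N'}=\Phi(\ol N)$, the bijections $g\ol{\langle u_i\rangle}\mapsto\Phi(g)h_i\ol{\langle u'_i\rangle}$ induce an isomorphism $M_N\to M'_{N'}$. These isomorphisms are equivariant and compatible, and $\Phi_*$ is their limit.
\end{proof}

\begin{lemma}\label{indecomposable}
Let $(F,\cL)$ be indecomposable. Then $[\ell]\neq0$ for every line $\ell$. Suppose further that $M(F,\cL)$ is a subspace of a direct sum $\bigoplus_\alpha D_\alpha$ of vector spaces, and that each $[\ell]$ lies in some $D_\alpha$. Then all the $[\ell]$ lie in the same $D_\alpha$.
\end{lemma}

\begin{proof}
Use the basis of Theorem \ref{quoted}(i). Then each $\delta e$ contains at least two lines.

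We claim that if $\delta U\subseteq\delta e$, then $U$ is constant on each side of $e$. If not, choose a vertex $g$ on one side, as far from $e$ as possible, such that $U$ is non-constant on the set of ends beyond $g$. Then $U$ is constant on each branch at $g$ that leads away from $e$, and these constants are not all equal. The Whitehead graph at $g$ stays connected when the direction of $e$ is deleted. So some axis joins two of these branches with different constants. The corresponding line lies in $\delta U$ but not in $\delta e$, which proves the claim.

It follows that the relation $\sum_{\ell\in\delta e}[\ell]=0$ has no vanishing non-empty proper subsum. So its terms are non-zero and lie in one summand $D_{\alpha(e)}$. As the Whitehead graphs are connected, $\alpha(e)$ is the same for all edges at a vertex, and hence for all edges of $T$.
\end{proof}

\begin{lemma}\label{pieces}
\begin{enumerate}
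\item[(i)] For a surface pair, all lines have the same non-zero class.
\item[(ii)] For a rigid pair, the classes of the lines are non-zero and pairwise distinct, and every other non-zero element of $M(F,\cL)$ has trivial stabilizer.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Use the basis given by a spine of the surface with one vertex. Each $\delta e$ then consists of two lines, and the Whitehead graph is a circle.

(ii) Suppose that $\delta U$ consists of one or two lines. Then $U$ and its complement are infinite, and they disconnect the complement of the corresponding points of the decomposition space. This contradicts Theorem \ref{quoted}(ii), and the first assertion follows.

Now let $c\neq1$ fix the class of a finite set $Y$ of lines, so that $Y+cY=\delta U$ for some clopen $U$. Replacing $c$ by $c^2$ and $U$ by $U+cU$, we may assume that $U$ contains neither the attracting point $c^+$ nor the repelling point $c^-$ of $c$. The sums
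$$W=\sum_{n\in\Z}c^nU,\qquad W_0=\sum_{n\geqslant0}c^nU$$
are locally finite on $\Omega=\partial F\setminus\{c^+,c^-\}$, so they are clopen subsets of $\Omega$.

Let $\ell$ be a line not containing $c$. Its ends lie in $\Omega$, and it belongs to only finitely many of the sets $c^nY$. By telescoping, $\ell$ never has exactly one end in $W$, and it has exactly one end in $W_0$ if and only if $\ell\in Y$. By Theorem \ref{quoted}(ii), $W$ is constant. Since $W_0$ agrees with $W$ near $c^+$ and vanishes near $c^-$, it extends to a clopen subset $U_0$ of $\partial F$. Every line in $Y+\delta U_0$ contains $c$, and there is at most one such line. So the class of $Y$ is zero or the class of a line.
\end{proof}

\section{Embedding in a graph of groups}\label{embedding}

Throughout this section $(F,\cL)$ is indecomposable, $M=M(F,\cL)$ and $\Gamma=\Gamma(M)$. Our aim is to describe $\Gamma$. We use the relative JSJ decomposition in the following form, writing $F_x$ for the stabilizer of $x$.

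\begin{theorem}[\cite{C}; see also \cite{GL}]\label{jsj}
The group $F$ acts with finite quotient on a bipartite tree $\cT$, whose two kinds of vertices are called cyclic and non-cyclic, with the following properties.
\begin{enumerate}
\item[(a)] The stabilizers of the cyclic vertices are pairwise distinct maximal cyclic subgroups of $F$, and every line is among them. A cyclic vertex that is not a line has valency at least $2$.
\item[(b)] If $v$ is non-cyclic, then $F_v$ is finitely generated. The stabilizers of the edges at $v$ are pairwise distinct and form a pattern $\cL_v$ in $F_v$. The pair $(F_v,\cL_v)$ is rigid or a surface pair.
\item[(c)] A cyclic vertex of valency $2$ that is not a line has a rigid neighbour.
\end{enumerate}
\end{theorem}

Two normalizations have been built into this statement. A line that is not already the stabilizer of a cyclic vertex is attached as a leaf to the vertex it fixes. At a vertex violating (c) one collapses the incident edges. This glues two boundary circles or attaches a M\"obius band, and so produces a surface vertex again. We call the cyclic and the surface vertices \emph{soft}.

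\begin{proposition}\label{generators}
The group $\Gamma$ is generated by $F$ and the groups $\ol{F_v}$ with $v$ soft.
\end{proposition}

\begin{proof}
We first decompose $M$ along $\cT$. For a non-trivial finitely generated subgroup $H\leqslant F$, let $B(H)$ be the space of clopen subsets of $\partial H$ modulo complementation. This is $H^1(H,kH)$, and restriction of cohomology classes corresponds to restriction of clopen sets. If $H$ is cyclic then $B(H)=k$. Let $E$ be the edge set of $\cT$. The edge groups are infinite and $H^2(F,kF)=0$, so the Mayer--Vietoris sequence with coefficients in $kF$ is
$$0\longrightarrow B(F)\longrightarrow\bigoplus_{v\in\cT}B(F_v)\xrightarrow{\ \alpha\ }k[E]\longrightarrow0.$$
Let $\beta\colon\bigoplus_vB(F_v)\to k[\cL]$ be the projection to the summands indexed by lines. On $B(F)$ it is $\delta$. Since $\alpha$ is onto, $M=k[\cL]/\beta(\ker\alpha)$ is the cokernel of $(\alpha,\beta)$ in $k[E]\oplus k[\cL]$.

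Let $E_v$ be the set of edges at $v$, which is finite if $v$ is cyclic. We have shown that $M$ is obtained from the spaces
$$M_v=\begin{cases}
M(F_v,\cL_v)&\text{if $v$ is non-cyclic},\\
k[E_v]/(\sum_{e\in E_v}e)&\text{if $v$ is cyclic and not a line},\\
k[E_v]&\text{if $v$ is a line},
\end{cases}$$
by identifying the classes $[e]$ of each edge $e$ at its two endpoints. These classes are non-zero, by (a) and Lemma \ref{pieces}. Thus $M$ is a tree of vector spaces amalgamated along one-dimensional subspaces. In particular each $M_v$ embeds in $M$. For a subtree $\cS$ put $M_\cS=\sum_{v\in\cS}M_v$. As in any such amalgam, $M_\cS\cap M_{\cS'}$ equals $M_{\cS\cap\cS'}$ if the subtrees meet, and lies in $k[e]$ if an edge $e$ separates them.

Let $e$ be an edge at a soft vertex $v$. If $v$ is a surface vertex, then $F_v$ fixes $[e]\neq0$. If $v$ is cyclic, then $F_e$ fixes $[e]$ and $\ol{F_v}=F_v\ol{F_e}$. In both cases $\ol{F_v}\leqslant\Gamma$. It remains to show that, for $0\neq m\in M$, the group $H=\Stab_F(m)$ fixes a soft vertex.

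\medskip\noindent\emph{Case 1: $m$ is the class of an edge.}
The edges with class $m$ form an $H$-invariant subtree $\cS$. If two of them meet at $v$, then by Lemma \ref{pieces}(ii) and the description of $M_v$, either $v$ is a surface vertex, or $v$ is cyclic of valency $2$ and not a line. By (c), $\cS$ therefore contains at most one surface vertex. If it contains none, then its non-cyclic vertices are leaves, so it has exactly one cyclic vertex. Either way $H$ fixes a soft vertex.

\medskip\noindent\emph{Case 2: $m$ is not the class of an edge.}
Now any two subtrees $\cS$ with $m\in M_\cS$ meet, so there is a smallest one. It is finite and $H$-invariant. If it contains an edge, then a subgroup of finite index in $H$ fixes a cyclic vertex $a$, and $H\leqslant F_a$ because $F_a$ is maximal cyclic. Otherwise it is a vertex $v$, and $H\leqslant F_v$. If $v$ is rigid, then $H=1$ by Lemma \ref{pieces}(ii).
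\end{proof}

We need three further known facts about free groups.

\begin{enumerate}
\item[(F1)] \emph{Malnormality} \cite[\S3]{WZ}. Let $C_1,\dots,C_r$ be pairwise non-conjugate maximal cyclic subgroups of $F$, and let $g\in\hF$. If $\ol{C_i}\cap g\ol{C_j}g^{-1}\neq1$, then $i=j$ and $g\in\ol{C_i}$.

\item[(F2)] \emph{Big powers}, going back to \cite{Bau}. Let $a_0,\dots,a_q\in F$ and $c_1,\dots,c_q\in F\setminus\{1\}$, with $q\geqslant1$. Suppose that $c_j$ does not commute with $a_jc_{j+1}a_j^{-1}$ for $1\leqslant j<q$. Then $a_0c_1^{n_1}a_1\cdots c_q^{n_q}a_q\neq1$ when all $|n_j|$ are large.

\item[(F3)] \emph{The product theorem} \cite{RZ93}. A product of finitely many finitely generated subgroups of $F$ is closed in the profinite topology.
\end{enumerate}

We use (F3) as follows. Suppose that $a_0h_1a_1\cdots h_qa_q=1$, where $a_j\in F$, $h_j\in\ol{H_j}$ and the $H_j\leqslant F$ are finitely generated. Then for each $N$ the same equation holds for some $h'_j\in H_j$ with $h'_jN=h_jN$. Indeed, choose $b_j\in H_j$ with $b_jN=h_jN$. The set
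$$a_0b_1(H_1\cap N)a_1\cdots b_q(H_q\cap N)a_q$$
is a translate of a product as in (F3), and its closure contains $1$.

Let $\cG$ be the graph of groups on $F\backslash\cT$, with its groups and stable letters realized in $F$. Define $\cG^+$ on the same graph by replacing each soft vertex group, and each edge group at a surface vertex, by its closure. The rigid vertex groups and the edge groups at rigid vertices are left unchanged.

\begin{proposition}\label{amalgam}
The natural homomorphism $\pi_1(\cG^+)\to\hF$ is an isomorphism onto $\Gamma$.
\end{proposition}

\begin{proof}
The image is $\Gamma$ by Proposition \ref{generators}. For injectivity, let $\ol\cG$ be obtained from $\cG$ by taking the closures of all its groups.

\medskip\noindent\emph{Claim 1: the abstract group $\pi_1(\ol\cG)$ embeds in $\hF$.}

Suppose that a reduced word of positive length has value $1$ in $\hF$. Being reduced means that certain of its syllables lie outside certain closed edge groups, which is an open condition. By (F3) with $N$ small, we get a reduced word of positive length in $\cG$ with value $1$ in $F$. This is impossible.

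\medskip
For a rigid vertex $v$ of $\cG$, let $P_v$ be obtained from $F_v$ by amalgamating $\ol{F_e}$ along $F_e$, for each edge $e$ of $\cG$ at $v$.

\medskip\noindent\emph{Claim 2: $P_v$ embeds in $\ol{F_v}$.}

An element of $P_v\setminus F_v$ has the form $a_0h_1a_1\cdots h_qa_q$ with $q\geqslant1$, $a_j\in F_v$ and $h_j\in\ol{F_{e_j}}\setminus F_{e_j}$, where $a_j\notin F_{e_j}$ whenever $e_j=e_{j+1}$. By Theorem \ref{jsj}(b), generators $c_j$ of the $F_{e_j}$ satisfy the hypothesis of (F2). Suppose the element has value $1$ in $\hF$. Then for each $N$, (F3) gives integers $n_j$ with $c_j^{n_j}N=h_jN$ and $a_0c_1^{n_1}a_1\cdots c_q^{n_q}a_q=1$. Since $h_j\notin F_{e_j}$, all $|n_j|$ are large when $N$ is small. This contradicts (F2).

\medskip
In $\cG^+$, replace each rigid vertex group $F_v$ by $P_v$, and each edge group at $v$ by its closure. This does not change the fundamental group, because each new copy of $\ol{F_e}$ is identified with a subgroup of the adjacent procyclic vertex group. By Claim 2, the resulting graph of groups has its vertex groups inside those of $\ol\cG$, and it has the same edge groups as $\ol\cG$. So its reduced words are reduced in $\ol\cG$, and Claim 1 applies.
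\end{proof}

Let $\cT^+$ be the Bass--Serre tree of $\cG^+$, on which $\Gamma$ acts. We keep the names cyclic, surface and rigid for its vertices. A cyclic vertex now has stabilizer $\hZ$. Edge stabilizers are non-trivial and abelian, and we record two properties.

\begin{enumerate}
\item[(T1)] The stabilizers of two edges at a cyclic vertex intersect non-trivially, since each has the form $n\Z$ or $n\hZ$ in $\hZ$, with $n\geqslant1$.
\item[(T2)] The stabilizers of distinct edges at a non-cyclic vertex intersect trivially, by (F1). So the fixed set of a non-trivial element is empty, a single vertex, or a star whose centre is its only cyclic vertex.
\end{enumerate}

\section{Proof of the main theorem}

Before the key proposition we deal with surfaces. A system of \emph{boundary elements} of a compact surface consists of one generator of one boundary subgroup for each boundary component.

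\begin{lemma}\label{surfaces}
Let $S,S'$ be compact connected surfaces with non-abelian fundamental groups and boundary elements $z_1,\dots,z_b$ and $z'_1,\dots,z'_b$, where $b\geqslant1$. Let $\Psi\colon\widehat{\pi_1S}\to\widehat{\pi_1S'}$ be an isomorphism taking each $z_j$ to a conjugate of $(z'_j)^{\lambda_j}$, where $\lambda_j\in\hZ^\times$ and $\lambda_1=\pm1$. Then all $\lambda_j=\pm1$, and some isomorphism $\pi_1S\to\pi_1S'$ takes each $z_j$ to a conjugate of $(z'_j)^{\lambda_j}$.
\end{lemma}

\begin{proof}
Cap off the boundary components with discs. The resulting closed surfaces have isomorphic first homology with coefficients in $\hZ$. So they are homeomorphic, and so are $S$ and $S'$.

Suppose that they are orientable. Inverting some boundary elements, we may assume that all carry the boundary orientation. The relations among the $z'_j$ in $H_1(S',\hZ)$ are then the multiples of $\sum z'_j=0$. Applying $\Psi$ to $\sum z_j=0$ gives $\sum\lambda_jz'_j=0$, so all $\lambda_j$ equal $\lambda_1$. Take a homeomorphism that respects the numbering of the boundary components, and preserves or reverses orientation according to the sign $\lambda_1$.

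Suppose that they are non-orientable. Among the connected double covers to which all boundary components lift, the orientation cover is the only one whose capped-off surface has torsion-free first homology. So $\Psi$ restricts to the completed groups of the orientation covers. It matches their boundary elements, with exponents $\pm\lambda_j$. By the orientable case all $\lambda_j=\pm1$. Every choice of signs is realized by a homeomorphism, since a boundary component can be reversed by sliding it around a one-sided curve.
\end{proof}

\begin{proposition}\label{key}
Let $\Phi$ be a matching of indecomposable pairs $(F,\cL)$ and $(F',\cL')$. Then some isomorphism $F\to F'$ takes each $u_i$ to a conjugate of $u'_i$. If $(F,\cL)$ is rigid, then $\Phi(F)$ is conjugate to $F'$.
\end{proposition}

\begin{proof}
We use primes for the objects of Section \ref{embedding} attached to $(F',\cL')$.

\medskip\noindent\emph{Claim 1: after composing $\Phi$ with an inner automorphism, $\Phi(\Gamma)=\Gamma'$ and all $h_i\in\Gamma'$.}

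For $g\in F$ we have $\Phi_*(g[u_i])=\Phi(g)h_i[u'_i]\in\Phi(g)h_iM'^+$. By Corollary \ref{direct} and Lemma \ref{indecomposable}, the coset $\Phi(g)h_i\Gamma'$ is independent of $g$ and $i$. After a conjugation it is $\Gamma'$. Then $h_i\in\Gamma'$, $\Phi(F)\leqslant\Gamma'$ and $\Phi_*(M)\subseteq M'^+$.

For $0\neq m\in M$, the group $\Phi(\ol{\Stab_F(m)})$ fixes the non-zero element $\Phi_*(m)$ of $M'^+$. So it lies in $\Gamma'$, by Corollary \ref{direct}. Thus $\Phi(\Gamma)\leqslant\Gamma'$.

The same argument for $\Phi^{-1}$ gives $a\in\hF$ with $\Phi^{-1}(\Gamma')\leqslant a\Gamma a^{-1}$ and $\Phi_*^{-1}(M'^+)\subseteq aM^+$. Then $aM^+$ contains $M\neq0$, so $a\in\Gamma$. This proves the claim.

\medskip
Identify $\Gamma$ with $\Gamma'$ by $\Phi$, so that $\Gamma$ acts on both $\cT^+$ and $\cT'^+$.

\medskip\noindent\emph{Claim 2: there is an equivariant isomorphism $f\colon\cT^+\to\cT'^+$ preserving the types of the vertices.}

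An element $g$ of a profinite group acting on a tree without inversions fixes a vertex, even if the action is not continuous (compare \cite{Ba76}). Otherwise $\ol{\langle g\rangle}$ would act by translations on the axis of $g$, and so map non-trivially to $\Z$. But a procyclic group is the product of a $2$-divisible group and a $3$-divisible group.

Let $v$ be a non-cyclic vertex of $\cT^+$. We show that $\Gamma_v$ fixes a unique vertex $f(v)$ of $\cT'^+$. Note that a non-abelian subgroup fixes at most one vertex, and that this vertex is non-cyclic.

If $v$ is a surface vertex, then $\Gamma_v$ is profinite. So each of its elements fixes a vertex, and hence so does each finitely generated subgroup \cite[I.6.5]{Se}. By uniqueness, all the non-abelian ones fix the same vertex, which is therefore fixed by $\Gamma_v$.

If $v$ is rigid, then $\Gamma_v$ is free, so it acts on $\cT'^+$ with trivial or cyclic edge stabilizers. Each line of its pattern lies in the profinite stabilizer of a cyclic vertex of $\cT^+$, and so fixes a vertex of $\cT'^+$. By rigidity, $\Gamma_v$ fixes a vertex.

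By symmetry and uniqueness, $f$ is an equivariant bijection between the sets of non-cyclic vertices. It preserves stabilizers. It therefore preserves types, since only the rigid stabilizers are countable.

Next let $a$ be a cyclic vertex of $\cT^+$. We show that $\Gamma_a$ fixes a cyclic vertex $f(a)$ of $\cT'^+$, which is unique by (T2). If $a$ is a translate of a line, this follows from $\Phi(u_i)=h_iu'_ih_i^{-1}$ with $h_i\in\Gamma'$. Otherwise $a$ has distinct neighbours $v_1,v_2$, and by (T1) some $g\in\Gamma_a\setminus\{1\}$ fixes both. Then $g$ fixes $f(v_1)\neq f(v_2)$, so it fixes a unique cyclic vertex of $\cT'^+$. This vertex is fixed by $\Gamma_a$, which centralizes $g$.

By symmetry again, $f$ is an equivariant bijection on cyclic vertices. If an edge $e$ joins $a$ to $v$, then $\Gamma_e\neq1$ fixes $f(a)$ and $f(v)$, so these are adjacent by (T2). The same holds for $f^{-1}$, and Claim 2 follows.

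\medskip
Passing to quotients, $f$ gives an isomorphism $x\mapsto x'$ between the underlying graphs of $\cG^+$ and $\cG'^+$. It also gives isomorphisms $\Phi_x\colon\cG^+(x)\to\cG'^+(x')$ that commute with the edge inclusions up to conjugation in the vertex groups. Each $\Phi_x$ is a restriction of $\Phi$ followed by an inner automorphism of $\Gamma'$. We now replace these by isomorphisms of the discrete groups.

Choose a generator $z_a$ of each cyclic vertex group of $\cG$. Choose the generator $z_e$ of each edge group at $a$ so that $z_e=z_a^{n_e}$ with $n_e>0$. Do the same for $\cG'$. Conjugating the $u_i$ in $F$ and the $u'_i$ in $F'$, we may assume that they are among the chosen vertex generators. Write
$$\Phi_a(z_a)=z_{a'}^{\lambda_a},\qquad\Phi_e(z_e)=z_{e'}^{\lambda_e},\qquad\lambda_a,\lambda_e\in\hZ^\times.$$
For $e$ at $a$ we have $n_e\lambda_a=n_{e'}\lambda_e$. Hence $n_e=n_{e'}$ and $\lambda_e=\lambda_a$.

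If $z_a=u_i$, then $z_{a'}=u'_i$ and $\lambda_a=1$, because $h_i\in\Gamma'$. If $e$ is an edge at a rigid vertex, then $\Phi_e$ is an isomorphism of infinite cyclic groups, so $\lambda_e=\pm1$. At a surface vertex, if one $\lambda_e$ is $\pm1$ then all are, by Lemma \ref{surfaces}. The graph is connected and $\cL\neq\emptyset$, so every exponent is $\pm1$.

Consequently $\Phi_x$ restricts to an isomorphism $\varphi_x\colon\cG(x)\to\cG'(x')$ when $x$ is an edge, a cyclic vertex or a rigid vertex. At a surface vertex, let $\varphi_x$ be given by Lemma \ref{surfaces}. The $\varphi_x$ commute with the edge inclusions up to conjugation in the vertex groups of $\cG'$. So they induce an isomorphism $F=\pi_1(\cG)\to\pi_1(\cG')=F'$ that agrees with each $\varphi_x$ up to conjugation \cite{Ba93}. It takes $u_i$ to a conjugate of $u'_i$.

Finally, if $(F,\cL)$ is rigid, we may take for $\cT$ the star whose centre is fixed by $F$ and whose leaves are the lines. By Claim 2, $\Phi(F)$ is conjugate to a rigid vertex group of $\cG'$. This is a finitely generated subgroup of $F'$ that is dense in $\hF'$, so it is $F'$.
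\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first reduce to a matching. Discard the trivial elements. Write $w_i=u_i^{n_i}$ and $w'_i=(u'_i)^{n'_i}$, where $n_i,n'_i>0$ and $u_i,u'_i$ generate maximal cyclic subgroups. Let $\Phi(w_i)=h_iw'_ih_i^{-1}$. By (F1), the centralizer of $w_i$ in $\hF$ is $\ol{\langle u_i\rangle}$, and likewise for $w'_i$. So $\Phi(u_i)=h_i(u'_i)^\lambda h_i^{-1}$ with $\lambda\in\hZ^\times$ and $\lambda n_i=n'_i$. This forces $n_i=n'_i$ and $\lambda=1$.

Also by (F1), for $\epsilon=\pm1$, the elements $u_i$ and $u_j^\epsilon$ are conjugate in $F$ if and only if they are conjugate in $\hF$. Hence this happens if and only if $u'_i$ and $(u'_j)^\epsilon$ are conjugate in $F'$. We may therefore discard repetitions, and assume that $\Phi$ is a matching of pairs $(F,\cL)$ and $(F',\cL')$.

Split $F$ freely relative to $\cL$ as far as possible. After conjugating the $u_i$ we get
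$$F=F_0*F_1*\dots*F_s,$$
where each $u_i$ lies in a factor, those in $F_0$ form part of a basis of $F_0$, and for $j\geqslant1$ those in $F_j$ define an indecomposable pair $(F_j,\cL_j)$. Put $M_j=M(F_j,\cL_j)$. In a basis adapted to this decomposition, the relations $\delta e$ show that $[u_i]=0$ for $u_i\in F_0$, and that
$$M(F,\cL)=\bigoplus_{j=1}^skF\otimes_{kF_j}M_j.$$

Call \emph{blocks} the subspaces $g\ol{M_j}$ of $\hM$, one for each $j\geqslant1$ and each coset $g\ol{F_j}$ in $\hF$. Their sum is direct. Indeed, $M_N$ is a direct sum indexed by the pairs $(j,gNF_j)$, and finitely many distinct blocks map into distinct summands for all small $N$. In particular, $\ol{F_j}$ is the stabilizer of $\ol{M_j}$. Make the same constructions for $F'$.

By Lemmas \ref{invariance} and \ref{indecomposable}, $\Phi_*$ maps each block into a block. So does its inverse, and therefore $\Phi_*$ maps blocks bijectively onto blocks. After renumbering, $s=s'$ and $\Phi_*(\ol{M_j})=g_j\ol{M'_j}$ for some $g_j\in\hF'$. Hence $\Phi(\ol{F_j})=g_j\ol{F'_j}g_j^{-1}$.

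The equation $\Phi_*[u_i]=h_i[u'_i]$ now shows, for each $j\geqslant0$, that $u_i\in F_j$ if and only if $u'_i\in F'_j$. When $j\geqslant1$ it also shows that $h_i\in g_j\ol{F'_j}$ for these $i$. So $g\mapsto g_j^{-1}\Phi(g)g_j$ restricts to a matching of $(F_j,\cL_j)$ with $(F'_j,\cL'_j)$. Proposition \ref{key} gives an isomorphism $F_j\to F'_j$ taking each $u_i\in F_j$ to a conjugate of $u'_i$.

The groups $F$ and $F'$ have the same rank, and hence so do $F_0$ and $F'_0$. Choose an isomorphism $F_0\to F'_0$ taking each $u_i\in F_0$ to $u'_i$. The free product of these isomorphisms has the required property.
\end{proof}

\begin{proof}[Proof of Corollary \ref{measures}]
We first show that if $\Phi\in\Aut(\hF)$ takes $\mathbf w\in F^r$ to $\mathbf w'\in F^r$, then so does an automorphism of $F$. If $\mathbf w$ generates a cyclic group $\langle u\rangle$, then $\Phi(u)\in F$, and we apply Theorem \ref{main} to $u$ and $\Phi(u)$.

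Otherwise we use a theorem of Lee \cite{L}, which strengthens one of Ivanov. It provides a word $v$ in $r$ variables such that, for $r$-tuples in a free group, $v(\mathbf a)=1$ exactly when $\mathbf a$ generates a cyclic group, and $v(\mathbf a)=v(\mathbf b)\neq1$ implies that $\mathbf a$ and $\mathbf b$ are simultaneously conjugate. Theorem \ref{main} gives $\varphi\in\Aut(F)$ with $v(\varphi(\mathbf w))=v(\mathbf w')\neq1$. So $\varphi(\mathbf w)$ is simultaneously conjugate to $\mathbf w'$.

Thus $\Aut(F)\mathbf w=F^r\cap\Aut(\hF)\mathbf w$. This set is closed, since $\Aut(\hF)$ is compact.

The passage to measures is standard (see \cite{HMP}). Suppose that $\mathbf w$ and $\mathbf w'$ have the same distribution in every finite group $Q$. By induction on $|Q|$, the numbers of epimorphisms $F\to Q$ taking $\mathbf w$, respectively $\mathbf w'$, to a given tuple are equal. Let $K_n$ be the intersection of the normal subgroups of index at most $n$ in $F$. Then some epimorphism $F\to F/K_n$ takes $\mathbf w$ to $\mathbf w'K_n$. It kills $K_n$, so it induces an automorphism of $F/K_n$. By compactness, some automorphism of $\hF$ takes $\mathbf w$ to $\mathbf w'$. The converse implication is clear.
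\end{proof}

\begin{proof}[Proof of Corollary \ref{vfree}]
Let $F\leqslant G$ be as in the definition of a rigid element, and put $F'=G'\cap\Phi(\hF)$. This is a normal subgroup of finite index in $G'$ with closure $\Phi(\hF)$. It is torsion-free and virtually free, hence free by Stallings' theorem.

Choose $n>0$ with $w^n\in F$. Since $\widehat G'=\hF'G'$, the map $\Phi$ takes each $G$-conjugate of $w^n$ to an $\hF'$-conjugate of an element of $F'$. The proof of Theorem \ref{main} shows that $\Phi$ restricts to a matching of the given rigid pattern with an indecomposable pattern in $F'$. By Proposition \ref{key}, we may assume after a conjugation that $\Phi(F)=F'$.

A non-abelian free group $F$ is its own normalizer in $\hF$. To see this, let $g$ normalize $F$ and let $x,y$ be distinct basis elements. By (F1) we have $g=f_1x^\lambda=f_2y^\mu$ with $f_1,f_2\in F$ and $\lambda,\mu\in\hZ$. Abelianizing gives $\lambda\in\Z$, so $g\in F$.

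It follows that $G$ and $G'$ are the normalizers of $F$ and $F'$ in $\widehat G$ and $\widehat G'$. Hence $\Phi(G)=G'$.
\end{proof}

\end{document}
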